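\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\hi}{\Pi_{\mathrm{hi}}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Maxwell's equations with half a derivative]
{An inverse problem for Maxwell's equations with a permittivity having half a derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}
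\subjclass[2020]{Primary: 35R30; Secondary: 35Q61, 78A46.}
\keywords{Inverse problems, Maxwell's equations, optical tomography, rough coefficients, Carleman estimates.}

\begin{document}

\begin{abstract}
We prove that measurements at one frequency determine the complex permittivity of a nonmagnetic inhomogeneity in $\R^3$, provided that it is bounded, uniformly elliptic and of class $W^{1/2,4}$. This class contains the bounded $H^1$ functions, the H\"older functions of exponent greater than $1/2$, and the bounded $W^{s,p}$ functions with $s>1/2$ and $sp\ge2$. At the same regularity we prove uniqueness in frequency domain optical tomography in every dimension $n\ge3$. The main tool is a Carleman estimate with a linear weight of size $\tau$ which holds on a subspace of codimension $o(\tau^{n-2})$.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

This article concerns the recovery of a rough, possibly discontinuous, permittivity from electromagnetic measurements at a fixed frequency. We start by describing the coefficients that we allow.

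\begin{definition}[Admissible coefficient]
Let $n\ge3$. A function $\e\in L^\infty(\R^n;\C)$ is \textbf{admissible} if
\begin{enumerate}
\item $\re\e$ is bounded below by a positive constant, and $\im\e\ge0$;
\item $\e-1$ has compact support;
\item $\e-1\in W^{1/2,4}(\R^n)$, that is,
\begin{equation}\label{slob}
\int_{\R^n}\int_{\R^n}\frac{|\e(x)-\e(y)|^4}{|x-y|^{n+2}}\,dx\,dy<\infty .
\end{equation}
\end{enumerate}
\end{definition}

\begin{remark}
For a bounded function which is constant outside a compact set, \eqref{slob} follows from each of the conditions
\[
C^{\alpha}\ \ (\alpha>1/2),\qquad W^{s,p}\ \ (1/2<s<1,\ sp\ge2),\qquad H^1 .
\]
For $W^{s,p}$ with $p\le4$, use $|\e(x)-\e(y)|^4\le C|\e(x)-\e(y)|^p$. For $p>4$, H\"older's inequality gives $\|\e(\cdot-y)-\e\|_{L^4}\le C|y|^s$, and the case of $C^\alpha$ is similar. For $H^1$, use the pointwise bound $|\e(x)-\e(y)|\le C\min\{1,|x-y|(g(x)+g(y))\}$, where $g\in L^2$ is the maximal function of $|\nabla\e|$, together with $\int\min\{1,g|y|\}^4|y|^{-n-2}\,dy=Cg^2$.
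\end{remark}

Let $\Omega\subset\R^3$ be a bounded Lipschitz domain and fix a wave number $k>0$. In a nonmagnetic medium with relative permittivity $\e$, the time harmonic Maxwell system is equivalent to
\begin{equation}\label{maxwell}
\curl\curl E-k^2\e E=0\qquad\text{in }\Omega .
\end{equation}
The imaginary part of $\e$ accounts for the conductivity. With $\nu$ the outer unit normal, the boundary data are
\[
\mathcal C_\e=\big\{(\nu\times E,\ \nu\times\curl E)|_{\partial\Omega}:\ E\in H(\curl;\Omega)\text{ solves \eqref{maxwell}}\big\}.
\]
We do not assume that any boundary value problem is uniquely solvable. Our main result is the following.

\begin{theorem}\label{main}
Let $\e_1,\e_2$ be admissible on $\R^3$, with $\e_1=\e_2$ outside $\Omega$. If $\mathcal C_{\e_1}=\mathcal C_{\e_2}$ for one $k>0$, then $\e_1=\e_2$.
\end{theorem}

In particular, an admissible permittivity is determined by measurements on any sphere enclosing the inhomogeneity.

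The method also applies to scalar equations. For a bounded Lipschitz domain $\Omega\subset\R^n$, an admissible $\gamma$ and $q\in L^\infty(\Omega;\C)$, put
\[
\mathcal C_{\gamma,q}=\big\{(u,\gamma\partial_\nu u)|_{\partial\Omega}:\ u\in H^1(\Omega),\ -\dv(\gamma\nabla u)+qu=0\big\},
\]
where the conormal derivative is understood weakly.

\begin{theorem}\label{scalar}
Let $n\ge3$. Let $\gamma_1,\gamma_2$ be admissible, with $\gamma_1=\gamma_2$ outside $\Omega$, and let $q_j,m_j\in L^\infty(\Omega;\C)$. Suppose that
\[
\mathcal C_{\gamma_1,\,q_1+zm_1}=\mathcal C_{\gamma_2,\,q_2+zm_2}
\]
for two distinct values of $z\in\C$. Then $m_1/\gamma_1=m_2/\gamma_2$ in $\Omega$. If in addition $m_1=m_2\ne0$ almost everywhere, then $\gamma_1=\gamma_2$ and $q_1=q_2$.
\end{theorem}

In acoustics $\gamma/m$ is the square of the sound speed. Thus two frequencies determine a bounded measurable sound speed, even though the density $1/\gamma$ is unknown. In optical tomography one modulation frequency $\omega$ suffices, because complex conjugation turns the data at $z=i\omega$ into the data at $z=-i\omega$.

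\begin{corollary}
Let $\gamma_j,q_j$ be as in Theorem \ref{scalar} and real valued. If $\mathcal C_{\gamma_1,q_1+i\omega}=\mathcal C_{\gamma_2,q_2+i\omega}$ for one real $\omega\neq0$, then $\gamma_1=\gamma_2$ and $q_1=q_2$.
\end{corollary}

Global uniqueness theorems of this kind go back to Sylvester and Uhlmann \cite{SU}, who solved Calder\'on's problem for smooth conductivities by means of complex geometric optics solutions. For equation \eqref{maxwell}, uniqueness at a fixed frequency was proved by Colton and P\"aiv\"arinta \cite{CP}, for smooth inhomogeneities and scattering data. Ola, P\"aiv\"arinta and Somersalo \cite{OPS} treated boundary data and a variable permeability. The regularity was lowered to $C^1$ by Caro and Zhou \cite{CZ}, and to Lipschitz continuity by Pichler \cite{Pi}. The use of two frequencies in acoustics is due to Nachman \cite{Na}. Arridge and Lionheart \cite{AL} showed that unmodulated light does not determine both coefficients of optical tomography.

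Low regularity has been studied most thoroughly for the static equation $\dv(\gamma\nabla u)=0$. Haberman and Tataru \cite{HT} introduced function spaces adapted to the conjugated Laplacian and averaged over the complex frequency. Their work was followed by uniqueness for unbounded gradients \cite{Ha} and for all Lipschitz conductivities \cite{CR}. Recently Chen, Jiang, Liu and Tao \cite{CJLT} reached $W^{1,2}$. Results below one derivative have appeared for H\"older conductivities in dimension three \cite{Holder} and in certain fractional Sobolev spaces \cite{Border}. In the other direction, static uniqueness fails in $L^\infty$ \cite{OAI} and in $W^{1,p}$ for $p<2$ \cite{Sharp}.

For nonmagnetic media, Theorem \ref{main} replaces the Lipschitz condition by a single condition which covers both $H^1$ and $C^\alpha$, $\alpha>1/2$. It includes the segment $sp=2$, $2\le p\le4$, of the Sobolev line on which the static threshold $W^{1,2}$ lies. Three limitations should be noted. Unlike \cite{OPS,CZ,Pi}, we do not recover a variable permeability. We assume that the two leading coefficients agree outside $\Omega$, and do not prove a boundary determination result. Finally, our argument does not settle the static Calder\'on problem in $W^{1/2,4}$.

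Our proof does not construct an individual complex geometric optics solution. There are about $\tau^{n-2}$ almost orthogonal harmonic exponentials of modulus $e^{\tau x_1}$. We show that, for suitable $\tau$ and a suitable direction $x_1$, the conjugated operator is uniformly invertible up to an error of rank $o(\tau^{n-2})$. Hence most linear combinations of these exponentials can be corrected to exact solutions, and this is enough for uniqueness. We use the shifted Fourier series of H\"ahner \cite{Hah}, and the weights and averaging of \cite{HT,Ha}. The splitting by level sets in Proposition \ref{split} is modelled on Cwikel's argument \cite{Cw}. All the estimates we need are proved below.

Section \ref{sec:avg} contains an averaged estimate for multiplication operators, from which we deduce the Carleman estimate in Section \ref{sec:carl}. The solutions are constructed in Section \ref{sec:sol}. In Section \ref{sec:id} we record the integral identities, and in Section \ref{sec:rec} we prove the two theorems.

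\section{An averaged estimate for multiplication operators}\label{sec:avg}

Write $B_r$ for the ball of radius $r$ about the origin, $Q=(-\pi,\pi)^n$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. Fix $\chi\in C_c^\infty(Q)$ with $\chi=1$ on $B_2$. We expand functions on $Q$ in the orthonormal basis
\[
(2\pi)^{-n/2}e^{i\xi\cdot x},\qquad \xi\in\Lambda=\mathbb Z^n+\tfrac12e_1 .
\]
Let $T$ be a large power of $2$ and let $\tau\in[T,2T]$. Put
\[
p(\xi)=|\xi|^2-\tau^2-2i\tau\xi_1,\qquad w(\xi)=1+|p(\xi)|/\tau .
\]
The function $w$ is even. Since $|\xi_1|\ge1/2$ on $\Lambda$,
\begin{equation}\label{floor}
|p|\ge\tau\qquad\text{and}\qquad w/2\le|p|/\tau\le w\qquad\text{on }\Lambda .
\end{equation}

Let $L\ge4$ be a constant, to be fixed in Section \ref{sec:carl}. Implicit constants may depend on $L$, but never on $T$ or $\tau$. We divide $\Lambda$ into $O(\log T)$ \emph{shells}, each with a dyadic \emph{size} $\delta$. The low shell of size $\delta$ is
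\[
S_\delta=\{\xi\in\Lambda:\ |\xi|\le LT,\ \delta\le w(\xi)<2\delta\},\qquad 1\le\delta\lesssim T .
\]
There is one more shell, the high shell $\{|\xi|>LT\}$, to which we assign the size $T$. Sums over $\delta$ run over all shells, so the value $T$ may occur twice. We denote the Fourier projections onto the shells by $\Pi_\delta$, and the one onto the high shell also by $\hi$. On a low shell,
\begin{equation}\label{shell}
|\xi_1|<\delta,\qquad \big||\xi|^2-\tau^2\big|<2\delta\tau,\qquad \big||\xi|-\tau\big|<2\delta .
\end{equation}
Comparing with the volume of a neighborhood of this set, we get $\#S_\delta\lesssim T^{n-2}\delta^2$. Parseval's identity then bounds the Hilbert--Schmidt norm of a block of the operator of multiplication by $g$:
\begin{equation}\label{trivial}
\|\Pi_\delta\, g\,\Pi_{\delta'}\|_{\HS}^2\lesssim T^{n-2}\min(\delta,\delta')^2\|g\|_{L^2}^2
\qquad\text{unless both shells are high.}
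\end{equation}

For oscillating $g$ this improves on average. Let $\Av$ denote the mean over $\tau\in[T,2T]$ and $R\in SO(n)$, and write $g^R(x)=g(Rx)$.

\begin{lemma}\label{average}
If $g\in L^2$ is supported in $B_2$ and both shells are low, then
\[
\Av\,\|\Pi_\delta\, g^R\,\Pi_{\delta'}\|_{\HS}^2\lesssim T^{n-2}(\delta\delta')^2\,\|g\|_{H^{-1}(\R^n)}^2 .
\]
\end{lemma}

\begin{proof}
Taking adjoints if necessary, we may assume $\delta\le\delta'$. Let $\hat g(\xi)=\int g(x)e^{-ix\cdot\xi}dx$. The squared norm is a constant multiple of $\sum_{\ell\in\mathbb Z^n}|\hat g(R\ell)|^2N_\tau(\ell)$, where $N_\tau(\ell)$ counts the points $\xi\in S_\delta$ with $\xi-\ell\in S_{\delta'}$. By \eqref{shell}, any such point satisfies
\begin{equation}\label{pairs}
|\xi_1|<\delta,\qquad|\ell_1|<2\delta',\qquad|\xi|+|\ell|\lesssim T,\qquad\big|2\xi\cdot\ell-|\ell|^2\big|\lesssim\delta'T .
\end{equation}
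These conditions do not involve $\tau$.

For fixed $\ell$, they hold for $O(\delta\delta'T^{n-1}/\langle\ell\rangle)$ points $\xi$. If $|\ell|<4\delta'$, this follows from the first and third conditions. Otherwise $|\ell_j|\gtrsim|\ell|$ for some $j\ge2$. Once the other coordinates are chosen, the last condition leaves $O(\delta'T/|\ell|)$ values of $\xi_j$.

By \eqref{shell}, a given $\xi$ lies in $S_\delta$ for a proportion at most $4\delta/T$ of the values of $\tau$. Hence the mean of $N_\tau(\ell)$ is at most
\[
C\,T^{n-2}\delta^2\delta'\,W(\ell),\qquad\text{where } W(\xi)=\langle\xi\rangle^{-1}\langle\xi_1/\delta'\rangle^{-2}.
\]
Since $g^R=\chi g^R$, we have $|\hat g(R\ell)|^2\lesssim\int|\hat g(R\xi)|^2|\hat\chi(\ell-\xi)|\,d\xi$. Moreover $W(\ell)\lesssim W(\xi)\langle\ell-\xi\rangle^3$. Therefore
\[
\sum_\ell|\hat g(R\ell)|^2W(\ell)\lesssim\int|\hat g(\xi)|^2\,W(R^{-1}\xi)\,d\xi .
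\]
For $n\ge3$, the first coordinate of a uniformly distributed unit vector has a bounded density. Thus the mean of $W(R^{-1}\xi)$ over $R$ is $O(\delta'\langle\xi\rangle^{-2})$, which proves the lemma.
\end{proof}

We will apply this to the operator
\[
M(g)={\sum_{\delta,\delta'}}'(\delta\delta')^{-1/2}\,\Pi_\delta\, g\,\Pi_{\delta'}\qquad\text{on }L^2(Q),
\]
where the prime means that the term with both shells high is omitted. For a finite measure $\kappa$, let $\kappa_T$ be its image under $x\mapsto x/T$. For a function this reads $\kappa_T=T^n\kappa(T\cdot)$.

\begin{proposition}\label{split}
Let $\eta>0$, and let $g$ be supported in $B_2$ and of one of the following types:
\begin{enumerate}
\item[(a)] $\|g\|_{L^2}\lesssim\eta^2$;
\item[(b)] $\|g\|_{L^4}\lesssim\eta$;
\item[(c)] $g=\kappa_T*f$, where $f$ is supported in $B_{3/2}$, $\|f\|_{L^4}\lesssim T^{1/2}\eta$, and $\kappa$ is a fixed finite signed measure on $\overline{B_1}$ with $\int d\kappa=0$.
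\end{enumerate}
Then for $0<t\le1$ we can write $M(g^R)=M'+M''$ with
\[
\|M'\|\lesssim t,\qquad \Av\,\|M''\|_{\HS}^2\lesssim t^{-2}\eta^4\,T^{n-2}\log T .
\]
\end{proposition}

\begin{proof}
Distinct blocks are orthogonal for the Hilbert--Schmidt inner product.

In case (a), take $M'=0$ and use \eqref{trivial} together with
\[
\sum_{\delta,\delta'}\frac{\min(\delta,\delta')^2}{\delta\delta'}\lesssim\log T .
\]

In case (b), the function $g\mathbf 1_{|g|\le t}$ contributes an operator of norm $O(t)$. The remainder has $L^2$ norm $O(t^{-1}\eta^2)$ and is treated as in (a).

In case (c), we truncate at a level that depends on the block. Put $f_{\delta\delta'}=f\mathbf 1_{|f|\le t\sqrt{\delta\delta'}}$ and
\[
M'={\sum_{\delta,\delta'}}'(\delta\delta')^{-1/2}\,\Pi_\delta\,(\kappa_T*f_{\delta\delta'})^R\,\Pi_{\delta'} .
\]
For any number $s\ge0$, the matrix with entries $s(\delta\delta')^{-1/2}\mathbf 1_{s\le t\sqrt{\delta\delta'}}$ has row and column sums $O(t)$, since these are geometric series. We apply Schur's test with $s=|f(Rx-y)|$, and then integrate with respect to $d|\kappa_T|(y)\,dx$. This gives
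\[
\Big|\int_Q(M'u)\,\bar v\Big|\lesssim t\int_Q\Big(\sum_\delta|\Pi_\delta u|^2\Big)^{1/2}\Big(\sum_\delta|\Pi_\delta v|^2\Big)^{1/2}\le t\,\|u\|_{L^2}\|v\|_{L^2}.
\]

It remains to estimate $M''=M(g^R)-M'$. Since $|\hat\kappa(\xi/T)|\lesssim\min(1,|\xi|/T)$, every $f'\in L^2$ satisfies
\[
\|\kappa_T*f'\|_{L^2}+T\|\kappa_T*f'\|_{H^{-1}}\lesssim\|f'\|_{L^2}.
\]
We use Lemma \ref{average} when both shells are low, and \eqref{trivial} when one is high and so has size $T$. In both cases, for $f'$ supported in $B_{3/2}$,
\[
\Av\,\|\Pi_\delta(\kappa_T*f')^R\,\Pi_{\delta'}\|_{\HS}^2\lesssim T^{n-4}(\delta\delta')^2\|f'\|_{L^2}^2 .
\]
Taking $f'=f-f_{\delta\delta'}$ and summing over the blocks, we obtain
\[
\Av\,\|M''\|_{\HS}^2\lesssim T^{n-4}\int|f|^2\sum_{\delta\delta'<|f|^2/t^2}\delta\delta'\;dx
\lesssim t^{-2}\,T^{n-4}(\log T)\,\|f\|_{L^4}^4 .
\]
In the last step the sum over $\delta'$ is geometric, and there are $O(\log T)$ values of $\delta$. As $\|f\|_{L^4}^4\lesssim T^2\eta^4$, the proof is complete.
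\end{proof}

\section{Carleman estimate on a subspace of small codimension}\label{sec:carl}

After a dilation, we may assume that $\overline\Omega$ lies in $B_1$ and that the two admissible coefficients equal $1$ outside $B_1$.

Write $U_\xi$, $\xi\in\Lambda$, for the Fourier coefficients of $U$, and define
\[
\|U\|_X^2=\sum_{\xi\in\Lambda}w(\xi)|U_\xi|^2,\qquad\|U\|_{X^*}^2=\sum_{\xi\in\Lambda}w(\xi)^{-1}|U_\xi|^2 .
\]
These spaces are dual under the bilinear pairing $\langle U,V\rangle=\int_QUV$, and $\|U\|_{X^*}\le\|U\|_{L^2}\le\|U\|_X$. As a set, $X$ consists of the $H^1$ functions which are antiperiodic in $x_1$ and periodic in the other variables. The product of two of them is periodic, so integration by parts produces no boundary terms.

Put $\nabla_\pm=\nabla\pm\tau e_1$, $\Delta_\pm=\nabla_\pm\cdot\nabla_\pm$ and $P_0=-\tau^{-1}\Delta_+$. The symbol of $P_0$ is $p/\tau$. By \eqref{floor}, both $P_0:X\to X^*$ and its inverse have norm at most $2$. On the high shell we have $w\asymp|\xi|^2/T\gtrsim T$, and hence
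\begin{equation}\label{embed}
\sum_\delta\delta\,\big(\|\Pi_\delta U\|_{L^2}^2+\|\Pi_\delta T^{-1}\nabla_\pm U\|_{L^2}^2\big)\lesssim\|U\|_X^2 .
\end{equation}

We perform the Liouville transformation only down to the scale $1/T$. Fix a radial $\phi\in C_c^\infty(B_{1/2})$ with $\phi\ge0$ and $\int\phi=1$, and let $\psi=\phi*\phi$. For an admissible $\e$ set
\[
h=\tfrac12\log\e,\qquad\tilde h=\psi_T*h,\qquad\sigma=e^{\tilde h},\qquad A=\nabla\tilde h,\qquad b=\e\sigma^{-2}-1 .
\]
The functions $\sigma$, $\sigma^{-1}$, $b$ and $A/T$ are uniformly bounded, and $\sigma=1$ outside $B_{3/2}$. Both $\im h$ and $\im\tilde h$ take values in a fixed interval $[0,\vartheta]$ with $\vartheta<\pi/4$. Since $1+b=e^{2(h-\tilde h)}$, it follows that
\begin{equation}\label{sector}
\re(1+b)\ge c_0>0 .
\end{equation}

For bounded $q$, define $P:X\to X^*$ and $D:X^n\to X^*$ by
\begin{align}
\langle PU,V\rangle&=\tau^{-1}\int_Q\Big(\e\,\nabla_+(U/\sigma)\cdot\nabla_-(V/\sigma)+q\sigma^{-2}UV\Big),\label{defP}\\
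\langle Da,V\rangle&=\tau^{-1/2}\int_Q\Big(\sigma b\,a\cdot\nabla_-V-\sigma(b+2)(A\cdot a)V\Big).\label{defD}
\end{align}
Thus $P=\tau^{-1}\sigma^{-1}e^{-\tau x_1}(-\dv\e\nabla+q)e^{\tau x_1}\sigma^{-1}$. Writing $\e=\sigma^2b+\sigma^2$ and integrating by parts in the second term, we find
\begin{equation}\label{meaningD}
\int_Q\e\,a\cdot\nabla_-(V/\sigma)=\tau^{1/2}\langle Da,V\rangle-\int_Q\sigma(\nabla_+\cdot a)V .
\end{equation}
Exchanging $\nabla_+$ and $\nabla_-$ defines operators $P_0^-$, $P^-$ and $D^-$.

\begin{definition}
A family of operators, indexed by a sequence $T\to\infty$, is \textbf{negligible} if it is the sum of a family of norm $o(1)$ and a family of rank $o(T^{n-2})$.
\end{definition}

\begin{proposition}\label{carleman}
Let $\e_1,\e_2$ be admissible and let $\mathcal U\subset SO(n)$ be open and nonempty. There is a sequence $T\to\infty$, together with choices of $\tau\in[T,2T]$ and $R\in\mathcal U$ for each $T$, such that the following holds for $\e=\e_1^R$, for $\e=\e_2^R$, and for any uniformly bounded $q$.
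\begin{enumerate}
\item[(i)] $P=\tilde P+Z$, where $\tilde P:X\to X^*$ is invertible, $\|\tilde P^{-1}\|\lesssim1$ and $\rank Z=o(T^{n-2})$. In particular,
\begin{equation}\label{carl}
\|U\|_X\lesssim\|PU\|_{X^*}\qquad\text{for }U\in\ker Z .
\end{equation}
\item[(ii)] Put $K=P-P_0$. Then $\hi K\hi$ is uniformly bounded and $K-\hi K\hi$ is negligible.
\item[(iii)] $D$ is negligible.
\end{enumerate}
The same statements hold for $P^-$ and $D^-$.
\end{proposition}

\begin{proof}
\emph{Step 1: the choice of $T$.} With $h_j=\frac12\log\e_j$, define $\eta=\eta(T)$ by
\[
\eta^4=T^{-1}+T^{n+2}\sum_{j=1}^2\int_{|y|\le1/T}\|h_j(\cdot-y)-h_j\|_{L^4}^4\,dy .
\]
The logarithm is Lipschitz on the range of $\e_j$. So \eqref{slob} shows that the sum of $\eta^4$ over all dyadic $T$ is finite. Since the sum of $1/\log T$ diverges, we may restrict $T$ to a sequence along which
\begin{equation}\label{smalleta}
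\eta^4\log T\to0 .
\end{equation}
By Minkowski's and H\"older's inequalities, for $h=h_j$ we have
\begin{equation}\label{moll}
\|b\|_{L^4}\lesssim\|h-\tilde h\|_{L^4}\lesssim T^{-1/2}\eta,\qquad
\|A\|_{L^4}\le\|\nabla(\phi_T*h)\|_{L^4}\lesssim T^{1/2}\eta .
\end{equation}

\emph{Step 2: the coefficients.} We expand \eqref{defP} and use $V\nabla_+U+U\nabla_-V=\nabla(UV)$. This gives
\begin{align*}
\tau\langle KU,V\rangle=\int_Q\Big(&b\,\nabla_+U\cdot\nabla_-V+(\Delta\tilde h)UV-bA\cdot(V\nabla_+U+U\nabla_-V)\\
&+(1+b)(A\cdot A)UV+q\sigma^{-2}UV\Big).
\end{align*}
The term with $q$ contributes an operator of norm $O(1/T)$ to $K$. We regard the other terms of $K$ as forms in $(U,T^{-1}\nabla_+U)$ and $(V,T^{-1}\nabla_-V)$. Up to the factor $T/\tau$, their coefficients are
\[
Tb,\qquad T^{-1}\Delta\tilde h,\qquad bA,\qquad T^{-1}(1+b)A\cdot A .
\]
By \eqref{moll}, the last two are of type (a) in Proposition \ref{split}. The second is a sum of functions of type (c), because
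\[
T^{-1}\Delta\tilde h=\sum_i(\partial_i\phi)_T*\partial_i(\phi_T*h).
\]
For the first, write $Tb=2T(h-\tilde h)+O(T|h-\tilde h|^2)$. The remainder is of type (a). With $\delta_0$ the Dirac mass, the fundamental theorem of calculus gives
\[
T(h-\tilde h)=(\delta_0-\psi)_T*\big[T(h-\tilde h)\big]+\sum_i\kappa^i_T*\partial_i\tilde h ,
\]
where the measures $\kappa^i$ are defined by
\[
\int f\,d\kappa^i=\int_0^1\!\!\int\psi(y)\,y_i\,f(sy)\,dy\,ds .
\]
They have total mass zero, as $\psi$ is even. So these terms are of type (c).

In the same normalization, the coefficients of $D$ are $T^{1/2}\sigma b$ and $T^{-1/2}\sigma(b+2)A$. They are of type (b). They are also $O(T^{1/2})$ in $L^\infty$, so that $\|\hi D\hi\|\lesssim T^{-1/2}$ by \eqref{embed}.

\emph{Step 3: the choice of $\tau$ and $R$.} Mollification commutes with rotations. Hence every coefficient for $\e_j^R$ is a combination, with bounded scalar factors, of functions $g^R$. Here $g$ runs through a list of bounded length, independent of $\tau$ and $R$, of functions of types (a)--(c).

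Apply Proposition \ref{split} to each $g$ with $t=(\eta^4\log T)^{1/8}$, which tends to zero by \eqref{smalleta}. As $\mathcal U$ has positive measure, we can choose $\tau$ and $R\in\mathcal U$ so that
\[
\|M''\|_{\HS}^2\lesssim t^6\,T^{n-2}
\]
for all $g$ in the list. Each $M''$ then has $O(t^4T^{n-2})$ singular values larger than $t$. Thus each $M(g^R)$ is negligible. By \eqref{embed}, so are $K-\hi K\hi$ and $D-\hi D\hi$. This proves (iii) and the second assertion of (ii).

\emph{Step 4: high frequencies.} If $U=\hi U$, then $\|U\|_{L^2}\le(LT)^{-1}\|\nabla U\|_{L^2}$. Using \eqref{defP}, \eqref{sector} and $|A|\lesssim T$, we get
\[
\tau\re\langle PU,\bar U\rangle\ge(c_0-C/L)\|\nabla U\|_{L^2}^2
\]
for large $T$, where $C$ depends only on $n$, $\phi$ and the bounds for $\e$. Fix $L$ so that $C/L\le c_0/2$. Then $\hi P\hi$ is uniformly coercive on $\hi X$. It is also uniformly bounded, by \eqref{defP}, which completes the proof of (ii).

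The operator $P_0+\hi K\hi$ is block diagonal. It equals $P_0$ on the low frequencies and $\hi P\hi$ on the high ones. By the Lax--Milgram lemma, it has a uniformly bounded inverse. Let $\tilde P$ be the sum of this operator and the part of $K-\hi K\hi$ of norm $o(1)$. This proves (i).

The operators $P^-$ and $D^-$ have the same coefficients, so the same choices work for them.
\end{proof}

\section{Construction of the solutions}\label{sec:sol}

In this section $T$, $\tau$ and $R$ are as in Proposition \ref{carleman}. We use the rotated coordinates and omit $R$ from the notation. The equations, and equality of the boundary data, are invariant under this rotation.

Let $N\asymp T^{n-2}$, and let $\theta_1,\dots,\theta_N\in\R^n$ satisfy
\begin{equation}\label{theta}
\theta_l\cdot e_1=0,\qquad|\theta_l|=\tau,\qquad|\theta_l-\theta_{l'}|\ge1\quad(l\ne l').
\end{equation}
Each function $e^{\tau x_1+i\theta_l\cdot x}$ is harmonic. For $c\in\C^N$ put
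\[
U_0=\chi\sum_lc_le^{i\theta_l\cdot x}.
\]
For any fixed $\chi'\in C_c^\infty(Q)$, Schur's test applied to the Gram matrix gives
\[
\Big\|\chi'\sum_l c_le^{i\theta_l\cdot x}\Big\|_{L^2}\lesssim|c| .
\]
Every term of $P_0U_0$ contains a derivative of $\chi$ and is of this form, with the $c_l$ multiplied by bounded factors. Therefore $P_0U_0=0$ in $B_2$, and $\|U_0\|_{L^2}+\|P_0U_0\|_{L^2}\lesssim|c|$. By \eqref{floor}, this implies
\begin{equation}\label{free}
\|U_0\|_X\lesssim|c|,\qquad\|\hi U_0\|_X\lesssim T^{-1/2}|c| .
\end{equation}

We say that a statement holds \emph{for most $c$} if it holds uniformly on a linear subspace of $\C^N$ of codimension $o(N)$. Finitely many such statements can be combined. If $Y(c)$ depends linearly on $c$ and $Z$ has rank $o(N)$, then $ZY(c)=0$ for most $c$. Hence, for negligible $G$,
\begin{equation}\label{most}
\|GY(c)\|\le o(1)\|Y(c)\|\qquad\text{for most }c .
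\end{equation}

\subsection{The Maxwell equations}
Let $n=3$ and $q=0$. Put
\[
a_0=(i\tau)^{-1}\nabla_+\times(U_0e_1)=(i\tau)^{-1}\nabla U_0\times e_1 .
\]
Then $\nabla_+\cdot a_0=0$, and the argument for \eqref{free} gives $\|a_0\|_X\lesssim|c|$. In $B_2$ we have
\begin{equation}\label{a0}
\Delta_+a_0=0,\qquad a_0=\sum_lc_l\,\tau^{-1}(\theta_l\times e_1)\,e^{i\theta_l\cdot x}.
\end{equation}

\begin{proposition}\label{maxsol}
Let $\e$ be $\e_1$ or $\e_2$. For most $c$ there are $a\in X^3$ and $U\in X$, depending linearly on $c$, such that the field
\begin{equation}\label{ansatz}
\mathcal E=a+\tau^{-1/2}\nabla_+(U/\sigma)
\end{equation}
has the following properties.
\begin{enumerate}
\item[(i)] $E=e^{\tau x_1}\mathcal E$ belongs to $H(\curl;B_2)$ and solves \eqref{maxwell} there.
\item[(ii)] $\nabla_+\cdot a=0$, and $\int_Q\e\,\mathcal E\cdot\nabla_-V=0$ for all $V\in X$.
\item[(iii)] $\|a-a_0\|_X+\|U\|_X\le o(1)|c|$.
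\end{enumerate}
\end{proposition}

\begin{proof}
With $\mathcal E$ given by \eqref{ansatz}, we solve the system
\begin{equation}\label{system}
P_0(a-a_0)=\tau^{-1}k^2\e\,\mathcal E,\qquad PU+Da=0 .
\end{equation}
Write $D=D'+D''$ with $\|D'\|=o(1)$ and $\rank D''=o(N)$, and set $U=-\tilde P^{-1}D'a$. By \eqref{embed},
\[
\|\tau^{-1}k^2\e\,\mathcal E\|_{X^*}\lesssim T^{-1}\|a\|_X+T^{-1/2}\|U\|_X\lesssim T^{-1/2}\|a\|_X .
\]
So for large $T$ the first equation in \eqref{system} can be solved for $a$ by a Neumann series. The resulting $a$ and $U$ are linear in $c$ and satisfy (iii). For most $c$ we have $ZU=0$ and $D''a=0$, and then the second equation holds too.

Let $r=\nabla_+\cdot a\in L^2(Q)$. By \eqref{defP}, \eqref{meaningD} and the second equation,
\[
\int_Q\e\,\mathcal E\cdot\nabla_-(V/\sigma)=-\int_Q\sigma rV,\qquad V\in X .
\]
In other words, $\nabla_+\cdot(\e\mathcal E)=\sigma^2r$ in $X^*$. Applying $\nabla_+\cdot$ to the first equation, we obtain
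\[
-\Delta_+r=k^2\sigma^2r .
\]
By \eqref{floor}, this gives $\tau\|r\|_{L^2}\lesssim\|r\|_{L^2}$. Hence $r=0$ for large $T$, which proves (ii). Finally, $\nabla_+\times\mathcal E=\nabla_+\times a\in L^2$, and
\[
\nabla_+\times\nabla_+\times\mathcal E=-\Delta_+a=-\Delta_+a_0+k^2\e\,\mathcal E .
\]
Together with \eqref{a0}, this proves (i).
\end{proof}

\subsection{The scalar equation}
Here Proposition \ref{carleman} is applied to $\gamma_1,\gamma_2$, and potentials are extended by zero outside $\Omega$. We need solutions of the two equations which have the same boundary data.

\begin{proposition}\label{scalsol}
Suppose that $\gamma_1=\gamma_2$ outside $\Omega$ and $\mathcal C_{\gamma_1,q_1}=\mathcal C_{\gamma_2,q_2}$. For most $c$ there are solutions
\[
u_j=e^{\tau x_1}U_j/\sigma_j\quad\text{of}\quad-\dv(\gamma_j\nabla u_j)+q_ju_j=0\ \text{ in }\Omega,\qquad j=1,2,
\]
with the same Cauchy data on $\partial\Omega$, such that $\|U_j-U_0\|_X\le o(1)|c|$.
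\end{proposition}

\begin{proof}
Let $P_j$, $\tilde P_j$, $Z_j$ and $K_j$ be the operators associated with $(\gamma_j,q_j)$. Put $U_1=\tilde P_1^{-1}P_0U_0$. For most $c$ we have $Z_1U_1=0$, so that $P_1U_1=P_0U_0$. The right hand side vanishes in $B_2$, and hence $u_1$ is a solution there.

Choose a solution $u_2$ of the second equation in $\Omega$ with the Cauchy data of $u_1$. By making this choice on a basis, we arrange that it is linear in $c$. Extend $u_2$ by $u_1$ to $Q\setminus\Omega$. Then $U_2=\sigma_2e^{-\tau x_1}u_2$ belongs to $X$. The conormal derivatives agree on $\partial\Omega$ and the coefficients agree outside $\Omega$. Therefore, for $V\in X$,
\[
\langle P_2U_2,V\rangle=\langle P_1U_1,\sigma_1V/\sigma_2\rangle=\langle P_0U_0,V\rangle ,
\]
where we used that $\sigma_1=\sigma_2=1$ on the support of $P_0U_0$.

We have shown that $P_j(U_j-U_0)=-K_jU_0$ for both values of $j$. For most $c$ the function $U_j-U_0$ lies in $\ker Z_j$. By \eqref{carl}, Proposition \ref{carleman}(ii), \eqref{free} and \eqref{most}, we conclude that
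\[
\|U_j-U_0\|_X\lesssim\|K_jU_0\|_{X^*}\le o(1)|c|
\]
for most $c$.
\end{proof}

\begin{remark}\label{minus}
Let $\theta_l'$ be a second family satisfying \eqref{theta}. For $d\in\C^N$ put
\[
V_0=\chi\sum_ld_le^{-i\theta_l'\cdot x},\qquad a_0'=-(i\tau)^{-1}\nabla V_0\times e_1 .
\]
Both propositions hold, with the same proofs, after exchanging $\nabla_+$ with $\nabla_-$ and replacing $e^{\tau x_1},U_0,a_0$ by $e^{-\tau x_1},V_0,a_0'$.
\end{remark}

\section{Integral identities}\label{sec:id}

The following identities are standard consequences of Green's formula.

\begin{proposition}\label{identity}
\begin{enumerate}
\item[(i)] Suppose that $\mathcal C_{\e_1}=\mathcal C_{\e_2}$, and let $E_j\in H(\curl;\Omega)$ solve \eqref{maxwell} for $\e_j$. Then $\int_\Omega(\e_1-\e_2)E_1\cdot E_2=0$.
\item[(ii)] Suppose that $\mathcal C_{\gamma,q_1}=\mathcal C_{\gamma,q_2}$, and let $u$ and $v$ solve the scalar equations with potentials $q_1$ and $q_2$. Then $\int_\Omega(q_1-q_2)uv=0$.
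\item[(iii)] Let $u$ and $v$ solve the scalar equations with the same $\gamma$ and with potentials $q+zm$ and $q+z'm$. Then
\[
(z-z')\int_\Omega m\,uv=\langle\gamma\partial_\nu u,v\rangle_{\partial\Omega}-\langle\gamma\partial_\nu v,u\rangle_{\partial\Omega}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\mathfrak b_j(E,E')=\int_\Omega(\curl E\cdot\curl E'-k^2\e_jE\cdot E')$. Let $E$ solve the second equation and have the boundary data of $E_1$. Green's formula gives $\mathfrak b_1(E_1,E_2)=\mathfrak b_2(E,E_2)$. Since $E-E_1$ has zero tangential trace and $E_2$ is a solution, we also have $\mathfrak b_2(E,E_2)=\mathfrak b_2(E_1,E_2)$. This proves (i). The same argument with the scalar forms proves (ii). For (iii), test the equation for $u$ with $v$, test the equation for $v$ with $u$, and subtract.
\end{proof}

\section{Recovering the coefficients}\label{sec:rec}

The subspaces of Section \ref{sec:sol} need not contain a single exponential. The next lemma allows us to read off Fourier transforms nevertheless.

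\begin{lemma}\label{matrix}
Let $\mathcal B$ be bilinear forms on $\C^N\times\C^N$ of uniformly bounded norm. If $|\mathcal B(c,d)|\le o(1)|c||d|$ for most $c$ and most $d$, then the diagonal entries satisfy $\min_l|\mathcal B_{ll}|\to0$.
\end{lemma}

\begin{proof}
Let $\mathcal B'$ be the composition of $\mathcal B$ with the orthogonal projections onto the two subspaces. Then $\|\mathcal B'\|=o(1)$, while $\mathcal B-\mathcal B'$ has bounded norm and rank $o(N)$. Hence $\sum_l|\mathcal B_{ll}|^2\le\|\mathcal B\|_{\HS}^2=o(N)$.
\end{proof}

\begin{lemma}\label{choice}
Let $F\in L^\infty(\R^n)$ be nonzero and supported in $\overline\Omega$. There are a nonempty open set $\mathcal U\subset SO(n)$ and $c_1>0$ with the following property. For every large $\tau$ there are families $\theta_l$ and $\theta_l'$ as in \eqref{theta}, with $N\asymp\tau^{n-2}$ and $|\theta_l-\theta_l'|\lesssim1$, such that
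\[
\Big|\int F^R(x)\,e^{i(\theta_l-\theta_l')\cdot x}\,dx\Big|\ge c_1\qquad\text{for all }l\text{ and all }R\in\mathcal U .
\]
\end{lemma}

\begin{proof}
Choose $\varrho>0$ and a rotation $R_0$ with $\hat F(\varrho R_0e_2)\ne0$. By continuity, $|\hat F(R\xi)|\ge c_1$ for $R$ in a neighborhood $\mathcal U$ of $R_0$ and $\xi$ in a neighborhood $\Xi$ of $\varrho e_2$.

Fix a small cap about $e_3$ in the unit sphere of $e_1^\perp$. Let $\{\theta_l\}$ be a maximal $1$-separated subset of its dilate by $\tau$. Then $N\asymp\tau^{n-2}$. Obtain $\theta_l'$ from $\theta_l$ by the rotation through the angle $\varrho/\tau$ in the $(e_2,e_3)$ plane which turns $e_3$ towards $e_2$. This rotation preserves \eqref{theta}, and
\[
\theta_l'-\theta_l=\frac\varrho\tau\big((\theta_l\cdot e_3)e_2-(\theta_l\cdot e_2)e_3\big)+O(1/\tau).
\]
This vector lies in $\Xi$ if the cap is small and $\tau$ is large. The integral in the statement equals $\hat F(R(\theta_l'-\theta_l))$.
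\end{proof}

\subsection{The permittivity}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $F=\e_1-\e_2$ is nonzero. Take $\mathcal U$ from Lemma \ref{choice}, then $T,\tau,R$ from Proposition \ref{carleman}, and then the families $\theta_l,\theta_l'$. As before, we work in the rotated coordinates. For most $c$ and most $d$, Proposition \ref{maxsol} and Remark \ref{minus} give solutions $e^{\tau x_1}\mathcal E_1$ and $e^{-\tau x_1}\mathcal E_2$ for $\e_1$ and $\e_2$, where
\[
\mathcal E_1=a+\tau^{-1/2}\nabla_+(U/\sigma_1),\qquad\mathcal E_2=a'+\tau^{-1/2}\nabla_-(V/\sigma_2).
\]
Since $F$ vanishes outside $\Omega$, Proposition \ref{identity}(i) reads
\begin{equation}\label{equal}
\int_Q\e_1\,\mathcal E_1\cdot\mathcal E_2=\int_Q\e_2\,\mathcal E_1\cdot\mathcal E_2 .
\end{equation}

By Proposition \ref{maxsol}(ii), we may drop the gradient part of $\mathcal E_2$ on the left, and the gradient part of $\mathcal E_1$ on the right. Since $\nabla_+\cdot a=\nabla_-\cdot a'=0$, formula \eqref{meaningD} then gives
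\begin{align*}
\int_Q\e_1\,\mathcal E_1\cdot\mathcal E_2&=\int_Q\e_1\,a\cdot a'+\langle D_1^-a',U\rangle,\\
\int_Q\e_2\,\mathcal E_1\cdot\mathcal E_2&=\int_Q\e_2\,a\cdot a'+\langle D_2a,V\rangle .
\end{align*}
Here $D_1^-$ and $D_2$ are the negligible operators associated with $\e_1$ and $\e_2$. By \eqref{most} and Proposition \ref{maxsol}(iii), both pairings are $o(1)|c||d|$ for most $c$ and most $d$. Replacing $a,a'$ by $a_0,a_0'$ causes an error of the same order. Thus \eqref{equal} implies
\[
\mathcal B(c,d):=\int F\,a_0\cdot a_0'=o(1)|c||d|
\]
for most $c$ and most $d$.

The form $\mathcal B$ is uniformly bounded on all of $\C^N\times\C^N$. By \eqref{a0}, its diagonal entries are
\[
\mathcal B_{ll}=\frac{\theta_l\cdot\theta_l'}{\tau^2}\int F\,e^{i(\theta_l-\theta_l')\cdot x}\,dx .
\]
The first factor tends to $1$ uniformly in $l$, and the integral has modulus at least $c_1$. This contradicts Lemma \ref{matrix}. Hence $\e_1=\e_2$.
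\end{proof}

\subsection{The coefficients of the scalar equation}

\begin{proof}[Proof of Theorem \ref{scalar}]
Let $z\ne z'$ be the two given values. Suppose that $F=m_1/\gamma_1-m_2/\gamma_2$, extended by zero outside $\Omega$, is nonzero. Choose $\mathcal U,T,\tau,R$ and the families $\theta_l,\theta_l'$ as in the previous proof.

Apply Proposition \ref{scalsol} to the potentials $q_j+zm_j$, and its version in Remark \ref{minus} to the potentials $q_j+z'm_j$. For most $c$ and most $d$ we obtain solutions
\[
u_j=e^{\tau x_1}U_j/\sigma_j,\qquad v_j=e^{-\tau x_1}V_j/\sigma_j ,
\]
whose Cauchy data do not depend on $j$. By Proposition \ref{identity}(iii),
\[
\int_\Omega m_1\sigma_1^{-2}U_1V_1=\int_\Omega m_2\sigma_2^{-2}U_2V_2 .
\]
Put $\tilde F=m_1\sigma_1^{-2}-m_2\sigma_2^{-2}$. It follows that
\[
\mathcal B(c,d):=\int_\Omega\tilde F\,U_0V_0=o(1)|c||d|
\]
for most $c$ and most $d$. The functions $\tilde F$ are uniformly bounded, and $\|\tilde F-F\|_{L^1}\to0$ by \eqref{moll}. So $\mathcal B$ is uniformly bounded, and $|\mathcal B_{ll}|\ge c_1-o(1)$ for every $l$. This contradicts Lemma \ref{matrix}, and we conclude that $m_1/\gamma_1=m_2/\gamma_2$.

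If $m_1=m_2\ne0$ almost everywhere, it follows that $\gamma_1=\gamma_2=:\gamma$. Suppose now that $F=(q_1-q_2)/\gamma$ is nonzero, and make the choices above for this $F$. This time we construct both $u_j$ and $v_j$ at the value $z$. Proposition \ref{identity}(ii) gives
\[
\int_\Omega(q_1-q_2)\sigma^{-2}U_1V_2=0 .
\]
The same argument, with $\tilde F=(q_1-q_2)\sigma^{-2}$, again contradicts Lemma \ref{matrix}. Hence $q_1=q_2$.
\end{proof}

\end{document}
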